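\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmMain}{Theorem \ref{thm:main}}
\newtheorem*{thmCT}{Theorem \ref{thm:CT}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\CAT}{CAT}

\title[Inequivalent boundaries of a $\CAT(0)$ group]{Boundaries of a $\CAT(0)$ group need not be equivariantly cell-like equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guilbault and Mooney proved that any two visual boundaries of a Croke--Kleiner admissible group are equivariantly cell-like equivalent. We prove that this fails for $\CAT(0)$ groups in general, which answers the equivariant form of a question of Bestvina. Our group acts geometrically on a one-parameter family of $3$-dimensional $\CAT(0)$ spaces whose boundaries fall into continuum many equivariant cell-like equivalence classes. The classes are distinguished by a rotation number that measures the failure of a Cannon--Thurston map to exist.
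\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic group determines its boundary together with the action on it, and Hruska--Kleiner \cite{HK} proved the same for $\CAT(0)$ groups with isolated flats. For other $\CAT(0)$ groups the visual boundary depends on the space. Bowers--Ruane \cite{BR} found two geometric actions of $F_2\times\Z$ for which the equivariant quasi-isometry has no continuous extension to the boundaries. Croke--Kleiner \cite{CK} found a group with two non-homeomorphic boundaries, and Wilson \cite{Wil} showed that their group has uncountably many.

It is natural to look for a weaker sense in which the boundary is unique. Any two boundaries of a $\CAT(0)$ group have the same shape \cite{Bes96,Ont}; see \cite{Gui} for a survey. Between shape equivalence and homeomorphism lies cell-like equivalence, the relation generated by maps whose point preimages have the shape of a point. It is strictly finer than shape equivalence, by an example of Ferry \cite{Fer}, and it has an evident equivariant version. Bestvina \cite[Question 2.6]{BesQ} asked whether any two boundaries of a $\CAT(0)$ group are cell-like equivalent. Guilbault--Mooney \cite{GM14} report that he favors the equivariant formulation:
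\begin{quote}
If a group $G$ acts geometrically on $\CAT(0)$ spaces $X$ and $X'$, are $\p X$ and $\p X'$ $G$-equivariantly cell-like equivalent?
\end{quote}
They developed a general approach to the question \cite{GM12} and gave a positive answer for the Croke--Kleiner admissible groups, which include the example of Croke--Kleiner \cite{GM14}. We prove that the answer in general is no.

\begin{thmMain}
There is a group $G$ that acts geometrically on $3$-dimensional $\CAT(0)$ spaces $X_\theta$, indexed by an open interval, with the following property. For each $\theta$, there are only countably many $\theta'$ such that $\p X_{\theta'}$ is $G$-equivariantly cell-like equivalent to $\p X_\theta$. In particular, $G$ has continuum many boundaries, no two of which are $G$-equivariantly cell-like equivalent.
\end{thmMain}

The spaces $X_\theta$ are all equivariantly homeomorphic. No dimension bound is imposed on the intermediate spaces in a cell-like equivalence.

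For admissible groups, Guilbault--Mooney obtain the equivalence from the limit set of the diagonal action on $X\times X'$, which maps onto both boundaries. Our second theorem shows that no construction of this kind works in general, even for torsion-free groups in dimension two.

\begin{thmCT}
There are $2$-dimensional $\CAT(0)$ complexes $W$ and $W'$ with geometric actions of a torsion-free group, an equivariant homeomorphism $\Phi\colon W\to W'$, and a point $\xi\in\p W$ such that the following hold.
\begin{enumerate}
\item The image under $\Phi$ of a geodesic ray representing $\xi$ accumulates at every point of the boundary of a flat in $W'$. In particular, the Cannon--Thurston map $\p W\to\p W'$ does not exist.
\item If $\widehat W$ is a metrizable compactification of $W$ to which the maps $W\to\overline W$ and $\Phi\colon W\to\overline{W'}$ both extend continuously, then the preimage of $\xi$ in $\widehat W$ is not cell-like.
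\end{enumerate}
\end{thmCT}

\begin{remark}
The group in Theorem~\ref{thm:main} has a torsion-free subgroup of index four, but the proof uses its involutions in an essential way. We do not settle the non-equivariant form of Bestvina's question. Nor do we settle the equivariant form for torsion-free groups, where we obtain only Theorem~\ref{thm:CT}.
\end{remark}

\subsection*{Method of proof}

Our argument is related to the work of Beeker--Cordes--Gardam--Gupta--Stark \cite{BCGGS} on normal subgroups of $\CAT(0)$ groups with isolated flats. They obstruct Cannon--Thurston maps by producing sequences $h_n$ and $h_nt^nh_0t^{-n}$ that have the same limit in one boundary, but travel with different slopes in a flat of the other space. They also use the fact that an equivariant map must respect the dynamics of an element that fixes the boundary of a flat pointwise. We take from them the general idea of comparing slopes in a flat; the involutions below also fix boundaries of flats pointwise.

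A single change of slope smears a boundary point over an arc, and a cell-like map can absorb an arc. We therefore arrange for the slope to change at every scale, always in the same direction. To do so, we tile the Euclidean plane by triangles in a pattern which, outside a central octagon, is invariant under $z\mapsto 3e^{i\theta}z$. Varying $\theta$ does not change the combinatorics of the tiling, but it turns straight rays into logarithmic spirals. Each triangle, however large, can be wrapped around one of sixteen fixed tori, much as large triangles arise in the presentations of Dicks--Leary \cite{DL}. In Section~\ref{sec:spiral} we glue these tori together and obtain a compact nonpositively curved complex whose universal cover contains the tiled plane as a flat. This proves Theorem~\ref{thm:CT}.

Ferry's example \cite{Fer} shows that a spiral around a circle can obstruct cell-like equivalence. Our spiral, however, lies inside a much larger boundary, and a cell-like equivalence has no reason to respect it. In Section~\ref{sec:reflections} we mark the spiral by group elements. Using a version of the reflection construction of Davis \cite{Dav}, we enlarge the group by involutions $\sigma_0,\sigma_1,\dots$ that fix the boundaries of a chain of flats running along the spiral. Consecutive involutions commute, so by Smith theory the chain of fixed sets lifts through every equivariant cell-like map. In Section~\ref{sec:nonexistence} we show that the rates at which maps to the circle wind along this chain form a countable invariant, and that this invariant contains $\theta/2$.

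\section{Preliminaries}

Throughout, $S^1=\R/2\pi\Z$. A \emph{lift} of a map to $S^1$ is a continuous real-valued function that reduces to it modulo $2\pi$. If a group $Q$ acts on a space $B$, then $B^Q$ denotes the fixed set. Our reference for $\CAT(0)$ geometry is \cite{BH}.

\subsection{Visual boundary}

Let $X$ be a proper $\CAT(0)$ space, and give $\overline X=X\cup\p X$ the cone topology. If $Q$ is a finite group of isometries, then $X^Q$ is non-empty, closed and convex. Moreover,
\begin{equation}\label{eq:fixed}
(\p X)^Q=\p(X^Q),
\end{equation}
because the ray from a fixed point of $X$ to a fixed point of $\p X$ is fixed pointwise.

Suppose a group acts geometrically on $X$ and $X'$, and $\Phi\colon X\to X'$ is an equivariant homeomorphism. The \emph{Cannon--Thurston map} $\p X\to\p X'$ is the continuous extension of $\Phi$ to the boundary, if there is one.

\begin{defn}
Suppose that a neighborhood of $o\in X$ is identified isometrically with a disc centered at $0\in\C$. The \emph{direction map} $u\colon\overline X-\{o\}\to S^1$ sends $x$ to the direction in which the geodesic from $o$ to $x$ leaves $o$.
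\end{defn}

The direction map is continuous, since geodesic projection onto a small circle about $o$ is continuous.

\begin{lemma}\label{lem:semicircle}
Let $U\subset X$ be non-empty, closed and convex, with $o\notin U$. Then $u(\overline U)$ lies in a closed semicircle. Hence $u|_{\overline U}$ has a lift, and any two values of a lift differ by at most $\pi$.
\end{lemma}

\begin{proof}
Let $x_0$ be the point of $U$ closest to $o$, and let $x\in U-\{x_0\}$. The triangle with vertices $o,x_0,x$ has angle at least $\pi/2$ at $x_0$ by \cite[Proposition II.2.4]{BH}, so it has angle at most $\pi/2$ at $o$. Thus $u(U)$, and by continuity $u(\overline U)$, lies within $\pi/2$ of $u(x_0)$. Since $\overline U$ is connected, the lift is unique up to a constant.
\end{proof}

\subsection{Nonpositively curved complexes}

A finite Euclidean polygonal complex is nonpositively curved if and only if the link of every point has \emph{girth} at least $2\pi$, meaning that each embedded loop in it has length at least $2\pi$ \cite[Chapter II.5]{BH}.

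\begin{lemma}\label{lem:flat}
Let $K$ be a finite nonpositively curved Euclidean polygonal complex. Suppose $f\colon\C\to K$ is locally injective and maps each polygon of a locally finite subdivision of $\C$ isometrically into a cell. Then $f$ lifts to an isometric embedding of $\C$ in the universal cover of $K$.
\end{lemma}

\begin{proof}
At each point, the circle of directions maps to an embedded loop of length $2\pi$ in a link. In a graph of girth at least $2\pi$, such a loop is isometrically embedded. So $f$ is locally an isometric embedding, and \cite[Proposition II.4.14]{BH} applies.
\end{proof}

A \emph{chain of circles} is a graph formed from a finite or bi-infinite sequence of circles of length $2\pi$ by gluing each circle to the next along a pair of antipodal points. The two gluing pairs in a circle are required to be distinct.

\begin{lemma}\label{lem:chain}
A chain of circles has girth at least $2\pi$.
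\end{lemma}

\begin{proof}
It suffices to treat finite chains, and we induct on the number of circles. Consider an embedded loop that lies neither in the last circle nor in the union of the others. It consists of half of the last circle and a path in the shorter chain joining the two gluing points. These points are antipodal on a circle in a graph of girth at least $2\pi$, so that path has length at least $\pi$.
\end{proof}

\begin{thm}\cite[Proposition II.11.13]{BH}\label{thm:tube}
Let $A$ and $M$ be compact nonpositively curved spaces, not necessarily connected. If the two ends of $A\times[-1,1]$ are attached to $M$ by local isometric embeddings, then the resulting space is nonpositively curved.
\end{thm}

The universal cover of such a space is a tree of spaces, and the part lying over any subtree is convex.

\subsection{Cell-like maps}

\begin{defn}
A compact metrizable space is \emph{cell-like} if it has the shape of a point. A continuous surjection of compact metrizable spaces is \emph{cell-like} if every point preimage is cell-like. Two compact metrizable $G$-spaces are \emph{$G$-equivariantly cell-like equivalent} if they are joined by a finite sequence
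\[
B_0\leftarrow B_1\rightarrow B_2\leftarrow\cdots\rightarrow B_k
\]
of $G$-equivariant cell-like maps between compact metrizable $G$-spaces.
\end{defn}

A cell-like space has the \v{C}ech cohomology of a point, with any coefficients. This is the only property of cell-like spaces that we use. Recall also that for compact $B$, the group $\check H^1(B;\Z)$ is the group of maps $B\to S^1$ modulo those that have a lift. It is countable if $B$ is metrizable.

\begin{thm}[Vietoris--Begle {\cite[Theorem 6.9.15]{Spa}}]\label{thm:VB}
A cell-like map induces an isomorphism on \v{C}ech cohomology.
\end{thm}

\begin{thm}[Smith; see {\cite[Chapter III, \S7]{Bre}}]\label{thm:smith}
Suppose a finite $2$-group $Q$ acts on a compact Hausdorff space $A$ with the mod~$2$ \v{C}ech cohomology of a point. Then $A^Q$ also has the mod~$2$ \v{C}ech cohomology of a point. In particular, $A^Q$ is non-empty and connected.
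\end{thm}

\begin{lemma}\label{lem:celllike}
Let $f\colon B'\to B$ be a $G$-equivariant cell-like map.
\begin{enumerate}
\item For every map $u'\colon B'\to S^1$ there are maps $u\colon B\to S^1$ and $g\colon B'\to\R$ with $u'=u\circ f+g \pmod{2\pi}$.
\item If $Q\le G$ is a finite $2$-group, then $f\colon (B')^Q\to B^Q$ is surjective and has connected fibers.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Theorem~\ref{thm:VB} in degree one. For (2), apply Theorem~\ref{thm:smith} to the action of $Q$ on $f^{-1}(b)$, for each $b\in B^Q$.
\end{proof}

\section{A complex containing a spiral}\label{sec:spiral}

\subsection{The tiling}

\begin{notation}
Let $\omega=e^{i\pi/4}$, and let $O\subset\C$ be the regular octagon with vertices $\omega^j$. For $\theta\in\R$, set
\[
\mu=3e^{i\theta},\qquad \nu=\omega\mu .
\]
Let $\Delta_-$ be the triangle with vertices $1,\mu,\nu$, and let $\Delta_+$ be the triangle with vertices $1,\omega,\nu$. We orient their sides and label them as follows.
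\[
\begin{array}{c|ccc}
 & p & q & h\\ \hline
\Delta_- & 1\to\mu & 1\to\nu & \mu\to\nu\\
\Delta_+ & \omega\to\nu & 1\to\nu & 1\to\omega
\end{array}
\]
\end{notation}

If $\theta=-\pi/8$, then the sixteen triangles $\omega^j\Delta_\pm$ triangulate the annulus between $O$ and $\mu O$. Both triangles are then isosceles with base $h$. The triangle $\Delta_-$ has half-base $3\sin(\pi/8)<1.2$ and height $3\cos(\pi/8)-1>1.7$. The triangle $\Delta_+$ has half-base $\sin(\pi/8)$ and height $3-\cos(\pi/8)$. So both are acute.

Fix an open interval $I\subset(-\pi/4,0)$ containing $-\pi/8$ on which the sixteen triangles remain acute and continue to triangulate the annulus. From now on $\theta\in I$. The plane is tiled by the central octagon $\mu^{-1}O$ and the triangles
\[
\omega^j\mu^k\Delta_\pm,\qquad j\in\Z/8,\quad k\ge-1 .
\]
The triangle $\omega^j\mu^k\Delta_-$ shares its $q$-side with $\omega^j\mu^k\Delta_+$, its $p$-side with $\omega^{j-1}\mu^k\Delta_+$, and its $h$-side with $\omega^j\mu^{k+1}\Delta_+$. In each case the two labels and orientations agree.

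\subsection{The complex}

Define flat tori $T_\pm=\C/\Lambda_\pm$, where
\[
\Lambda_-=\Z\cdot2(\nu-1)+\Z\cdot\tfrac23(\nu-\mu),\qquad
\Lambda_+=\Z\cdot2(\nu-1)+\Z\cdot2(\omega-1).
\]
The sides of $\Delta_\pm$ extend to closed geodesics in $T_\pm$, which we parametrize by $t\in\R/2\Z$:
\[
\begin{array}{c|ccc}
 & p(t) & q(t) & h(t)\\ \hline
T_- & 1+t(\mu-1) & 1+t(\nu-1) & \mu+t(\nu-\mu)/3\\
T_+ & \omega+t(\nu-\omega) & 1+t(\nu-1) & 1+t(\omega-1)
\end{array}
\]
Geodesics with the same label have the same speed in the two tori. In the given bases of the lattices, the classes of $p,q,h$ are $(1,-3),(1,0),(0,1)$ in $T_-$ and $(1,-1),(1,0),(0,1)$ in $T_+$. So all six geodesics are simple. The geodesics $p$ and $q$ in $T_-$ cross three times, and every other pair in the same torus crosses once. The crossings are
\begin{equation}\label{eq:crossings}
\begin{aligned}
T_-:&\quad p(0)=q(0),\quad p(1)=h(0),\quad q(1)=h(1),\quad p(\tfrac23)=q(\tfrac23),\quad p(\tfrac43)=q(\tfrac43);\\
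T_+:&\quad q(0)=h(0),\quad p(0)=h(1),\quad p(1)=q(1).
\end{aligned}
\end{equation}
The first three crossings in each row are the images of the vertices of $\Delta_\pm$.

Let $\beta\subset T_+$ be the image of the segment in $\Delta_+$ from $q(\frac23)$ to $p(\frac23)$. It is parallel to $h$ and has length $|\omega-1|/3$. The geodesics $p,q,h$ in $T_+$ lift to the lines on which some barycentric coordinate of $\Delta_+$ is an even integer. Hence the interior of $\beta$ misses all three.

\begin{defn}
Take copies $T_-^j$ and $T_+^j$ of the two tori, for $j\in\Z/8$. Preserving parameters, identify the geodesics $q$ and $h$ of $T_-^j$ with those of $T_+^j$, and identify the geodesic $p$ of $T_-^j$ with that of $T_+^{j-1}$. Denote the resulting closed curves by $q^j$, $h^j$ and $p^j$.

Let $m^j=p^j(\frac23)=q^j(\frac23)$. The copy $\beta^j\subset T_+^j$ of $\beta$ runs from $m^j$ to $m^{j+1}$. Attach a regular Euclidean octagon $D$ of side length $|\omega-1|/3$ along the loop $\beta^0\beta^1\cdots\beta^7$. Call the resulting space $K_\theta$.
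\end{defn}

After subdivision, $K_\theta$ is a finite Euclidean polygonal complex. Each torus maps to it by a locally injective map.

\begin{prop}\label{prop:npc}
The complex $K_\theta$ is nonpositively curved.
\end{prop}

\begin{proof}
Away from the crossings \eqref{eq:crossings}, a link is a union of arcs of length $\pi$ with the same two endpoints, so it has girth $2\pi$. There are two kinds of crossing points.

\medskip
\noindent\textbf{Case 1: the images of the vertices of $\Delta_\pm$.} By \eqref{eq:crossings}, the six points
\begin{equation}\label{eq:hexagon}
h^j(0),\quad q^j(0),\quad p^j(0),\quad h^{j-1}(1),\quad q^{j-1}(1),\quad p^j(1)
\end{equation}
are identified to a single point $v^j$. Each of them contributes a pair of opposite directions to the link of $v^j$. Any two that are cyclically consecutive in \eqref{eq:hexagon} form a crossing in one torus, and that torus contributes a circle of length $2\pi$ containing both pairs. So the link consists of six circles glued cyclically along antipodal pairs.

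The distances between the two pairs in these circles are the six angles of $\Delta_-$ and $\Delta_+$, because these angles are acute. Their sum is $2\pi$. The link has an infinite cyclic cover that is a chain of circles. An embedded loop that lifts to a loop in this cover has length at least $2\pi$ by Lemma~\ref{lem:chain}. Any other loop crosses each of the six circles from one pair to the other, so it also has length at least $2\pi$.

\medskip
\noindent\textbf{Case 2: the points $p^j(t)=q^j(t)$ with $t=\frac23$ or $\frac43$.} The tori $T_+^j$, $T_-^j$ and $T_+^{j-1}$ contribute a chain of three circles. The first two are glued along the directions of $q^j$, and the last two along the directions of $p^j$. If $t=\frac43$, this is the whole link, and Lemma~\ref{lem:chain} applies.

If $t=\frac23$, then $D$ adds an arc of length $3\pi/4$. It joins the direction of $\beta^j$ in the first circle to the direction of $\beta^{j-1}$ in the third. A path in the chain between these two directions must pass through both gluing pairs. Its length is therefore at least the sum of three acute angles: that of $\Delta_+$ at $1$, that of $\Delta_-$ at $1$, and that of $\Delta_+$ at $\omega$. In the plane, these three angles together with the corner of $O$ fill a neighborhood of the point $1$. So their sum is $2\pi-3\pi/4$, and every embedded loop containing the new arc has length at least $2\pi$.
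\end{proof}

Let $W_\theta$ be the universal cover of $K_\theta$. By Lemma~\ref{lem:flat}, each lift of a map $\C\to T_\pm^j\to K_\theta$ is an isometric embedding. We call its image a \emph{flat over $T_\pm^j$}.

\subsection{The spiral flat}

Define $f_\theta\colon\C\to K_\theta$ as follows. Send the triangle $\omega^j\mu^k\Delta_\pm$ by the label-preserving isometry onto the triangle
\[
\nu+3^k(\Delta_\pm-\nu),
\]
and then project to $T_\pm^j$. For $k=-1$, the $h$-side of $\omega^j\mu^{k}\Delta_+$ is sent to $\beta^j$. So the map extends over the central octagon $\mu^{-1}O$ by an isometry onto $D$.

\begin{prop}\label{prop:spiral}
The map $f_\theta$ is well defined and lifts to an isometric embedding $F_\theta\colon\C\to W_\theta$.
\end{prop}

\begin{proof}
Consider a side of a triangle that is not a side of the central octagon. We claim that it runs in the positive direction along the geodesic with its label, and ends at parameter $1$. It has the correct direction, so we need only check its endpoint.

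Four of the six sides of $\Delta_-$ and $\Delta_+$ end at $\nu$, and for these the claim is immediate. The $p$-side of the rescaled $\Delta_-$ ends at $\nu+3^k(\mu-\nu)$. This point is congruent to $\mu=p(1)$ modulo $\Lambda_-$, since $3^{k+1}-3$ is an even integer for $k\ge-1$. The $h$-side of the rescaled $\Delta_+$ ends at $\nu+3^k(\omega-\nu)$. This point is congruent to $\omega=h(1)$ modulo $\Lambda_+$, since $3^k-1$ is an even integer for $k\ge0$. This proves the claim.

The tori were glued in the same pattern as the triangles. By the claim, two adjacent triangles therefore induce the same map on their common side, and $f_\theta$ is well defined.

By Lemma~\ref{lem:flat}, it remains to check local injectivity. This is clear in the interior of a tile and along the interior of a side of the octagon. At an interior point of any other side, the two half-discs map into different tori. The corresponding circles in the link meet only in the two directions of that side.

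At a vertex $\omega^j\mu^k$ with $k\ge0$, the six sides map to the six different pairs of directions listed in \eqref{eq:hexagon}. The six corners map to acute arcs in six different circles, so they form an embedded loop. At a vertex of the central octagon, the four corners map to the arc contributed by $D$ and to acute arcs in the three circles of Case~2. These also form an embedded loop.
\end{proof}

We now compare different parameters. For $\theta,\theta'\in I$, the affine maps $\Delta_\pm(\theta)\to\Delta_\pm(\theta')$ preserve the lattices, the parametrized geodesics, and $\beta$. Together with the identity on $D$, they induce a homeomorphism $K_\theta\to K_{\theta'}$. We identify all the spaces $K_\theta$ in this way. Thus we have one space with a family of metrics, and its fundamental group $G_0$ is torsion-free and acts geometrically on every $W_\theta$.

Choose the lifts $F_\theta$ so that they all send the central octagon onto the same lift of $D$, and let $o=F_\theta(0)$. The equivariant homeomorphism $\Phi\colon W_\theta\to W_{\theta'}$ then satisfies $\Phi\circ F_\theta=F_{\theta'}\circ\varphi$. Here $\varphi\colon\C\to\C$ is the homeomorphism that carries each tile for $\theta$ affinely to the corresponding tile for $\theta'$. Writing $\mu'=3e^{i\theta'}$, we have
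\begin{equation}\label{eq:selfsimilar}
\varphi(\mu z)=\mu'\varphi(z)\qquad\text{for } z\notin\mu^{-1}O .
\end{equation}
The point $o$ has a Euclidean neighborhood in $W_\theta$, which we identify with a disc in $\C$ by $F_\theta$. By Proposition~\ref{prop:spiral}, the direction map $u_\theta$ at $o$ satisfies
\begin{equation}\label{eq:arg}
u_\theta(F_\theta(z))=\arg z .
\end{equation}

\begin{thm}\label{thm:CT}
There are $2$-dimensional $\CAT(0)$ complexes $W$ and $W'$ with geometric actions of a torsion-free group, an equivariant homeomorphism $\Phi\colon W\to W'$, and a point $\xi\in\p W$ such that the following hold.
\begin{enumerate}
\item The image under $\Phi$ of a geodesic ray representing $\xi$ accumulates at every point of the boundary of a flat in $W'$. In particular, the Cannon--Thurston map $\p W\to\p W'$ does not exist.
\item If $\widehat W$ is a metrizable compactification of $W$ to which the maps $W\to\overline W$ and $\Phi\colon W\to\overline{W'}$ both extend continuously, then the preimage of $\xi$ in $\widehat W$ is not cell-like.
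\end{enumerate}
\end{thm}

\begin{proof}
Let $W=W_\theta$ and $W'=W_{\theta'}$ with $\theta\ne\theta'$. Let $\xi$ be the endpoint of the ray $\gamma(t)=F_\theta(t)$, $t\ge1$.

The homeomorphism $\varphi$ preserves orientation and fixes $0$. So $\arg\varphi(z)-\arg z$ has a lift $\delta$ on the complement of the central octagon. By \eqref{eq:selfsimilar}, the difference $\delta(\mu z)-\delta(z)$ is a constant congruent to $\theta'-\theta$ modulo $2\pi$, and this constant is not zero. Hence $|\delta(z)|\to\infty$ as $z\to\infty$. The path $\varphi(t)$ therefore winds around the origin infinitely often as it tends to infinity, which proves (1).

For (2), let $\pi$ and $\pi'$ be the two extensions, and let $A=\pi^{-1}(\xi)$. Since $\Phi$ is proper, $\pi'(A)\subset\p W'$. So $u_{\theta'}\circ\pi'$ is defined near $A$. If $A$ were cell-like, this map would have a lift on $A$, and hence on a compact neighborhood of $A$. The ray $\gamma$ eventually stays in that neighborhood. By \eqref{eq:arg}, the function $\delta(t)$ would then be bounded, a contradiction.
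\end{proof}

\section{Reflections in flats}\label{sec:reflections}

In this section we write $K=K_\theta$, $T_\pm=T_\pm^0$ and $J=[-1,1]$. Let $C$ be the disjoint union of the two circles $q^0$ and $h^0$. It maps to both $T_-$ and $T_+$, and the two compositions to $K$ agree.

\begin{defn}
Using the maps $C\to T_\pm\to K$ as attaching maps, form the spaces
\[
M=(K\times\p J)\cup(T_-\times J),\qquad N=(T_+\times\p J)\cup(C\times J).
\]
The maps $T_+\to K$ and $C\to T_-$ induce a map $N\to M$. Use it to form
\[
Y_\theta=(M\times\p J)\cup(N\times J).
\]
All products carry the product metric.
\end{defn}

Thus $Y_\theta$ is the union of the four pieces
\[
K\times\p J\times\p J,\qquad T_-\times J\times\p J,\qquad T_+\times\p J\times J,\qquad C\times J\times J .
\]
Let $s,t\colon Y_\theta\to J$ be the last two coordinates. Changing their signs defines an isometric action of $(\Z/2)^2$ on $Y_\theta$.

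\begin{prop}\label{prop:double}
The space $Y_\theta$ is nonpositively curved, and each of the four copies of $K$ is locally convex in it.
\end{prop}

\begin{proof}
The spaces $M$ and $N$ are nonpositively curved by Theorem~\ref{thm:tube}. The proposition follows from a second application of that theorem, once we show that a lift $\widetilde N\to\widetilde M$ is an isometric embedding.

The space $\widetilde M$ is a tree of copies of $W_\theta$ joined by slabs $P\times J$, where $P$ is a flat over $T_-$. The space $\widetilde N$ is a tree of planes joined by strips $L\times J$, where $L$ is a line over $C$. Each plane of $\widetilde N$ maps onto a flat $P'$ over $T_+$. An adjacent strip $L\times J$ maps into the slab $P\times J$, where $P$ is the flat over $T_-$ that contains $L$.

The intersection $P\cap P'$ is convex and contains no $2$-cell, so it equals $L$. Hence distinct strips adjacent to $P'$ map into distinct slabs. It follows that the tree of $\widetilde N$ embeds in the tree of $\widetilde M$, and that $\widetilde N$ embeds in $\widetilde M$. Let $M'\subset\widetilde M$ be the convex subspace lying over this subtree.

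By Lemma~\ref{lem:flat}, the union of a half-plane of $P$ and a half-plane of $P'$, both bounded by $L$, is a flat. So the closest-point projection $W_\theta\to P'$ restricts on $P$ to the orthogonal projection onto $L$. We may therefore define a retraction $M'\to\widetilde N$ by projecting each copy of $W_\theta$ onto its flat $P'$ and each slab onto its strip. This retraction does not increase the lengths of paths. Hence $\widetilde N$ is isometrically embedded in $M'$, and so in $\widetilde M$.
\end{proof}

\begin{notation}
Let $X_\theta$ be the universal cover of $Y_\theta$, a proper $3$-dimensional $\CAT(0)$ space. Let $G$ be the group of all lifts to $X_\theta$ of elements of $(\Z/2)^2$. It contains $\pi_1(Y_\theta)$ with index four and acts geometrically on $X_\theta$. Our identification of the spaces $K_\theta$ induces an identification of the spaces $Y_\theta$ that respects the action of $(\Z/2)^2$. So $G$ does not depend on $\theta$.

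Identify $W_\theta$ with a fixed lift of $K\times\{(1,1)\}$, which is a convex subspace of $X_\theta$. The point $o$ still has a Euclidean neighborhood in $X_\theta$. The direction map extends to $u_\theta\colon\overline{X_\theta}-\{o\}\to S^1$, and \eqref{eq:arg} still holds.
\end{notation}

Consider the sequence of triangles
\[
\Delta_{2k}=\mu^k\Delta_+,\qquad \Delta_{2k+1}=\mu^k\Delta_-,\qquad k\ge0 .
\]
Consecutive triangles share a side, labeled alternately $q$ and $h$. The triangle $F_\theta(\Delta_n)$ lies in a flat $P_n\subset W_\theta$, which lies over $T_+$ for even $n$ and over $T_-$ for odd $n$. The intersection $L_n=P_n\cap P_{n+1}$ is a line over $C$.

A slab $P_n\times J\subset X_\theta$ is attached to $W_\theta$ along $P_n\times\{1\}=P_n$. Let $\sigma_n\in G$ be the element that acts on this slab by $(x,r)\mapsto(x,-r)$. It is a lift of the sign change of $t$ for even $n$, and of $s$ for odd $n$. Neither $P_n$ nor $\sigma_n$ depends on $\theta$.

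\begin{lemma}\label{lem:involutions}
Let $U_n$ be the closed $1$-neighborhood of the fixed set of $\sigma_n$ in $X_\theta$.
\begin{enumerate}
\item The element $\sigma_n$ is an involution, and it commutes with $\sigma_{n+1}$.
\item The element $\sigma_n$ fixes the circle $\p P_n$ pointwise, and $\p P_n\cap\p P_{n+1}\ne\emptyset$.
\item The set $U_n$ is convex, contains $P_n$, and does not contain $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two slabs $P_n\times J$ and $P_{n+1}\times J$ each contain a face of a lift $L_n\times J\times J$ of a component of $C\times J\times J$. The elements $\sigma_n$ and $\sigma_{n+1}$ act on this lift by the two coordinate reflections. So $\sigma_n^2$ and $[\sigma_n,\sigma_{n+1}]$ are deck transformations with a fixed point, and they are trivial. This proves (1).

The element $\sigma_n$ fixes the flat $P_n\times\{0\}$, which is parallel to $P_n$ at distance $1$. The endpoints of $L_n$ lie in both $\p P_n$ and $\p P_{n+1}$. This proves (2), and shows that $P_n\subset U_n$.

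A neighborhood of a convex set is convex. Finally, suppose $n$ is odd; the even case is the same with $t$ in place of $s$. The function $s$ on $X_\theta$ is $1$-Lipschitz, vanishes on the fixed set of $\sigma_n$, and equals $1$ on a neighborhood of $o$. So $o$ is at distance greater than $1$ from the fixed set.
\end{proof}

\section{The nonexistence of equivariant cell-like equivalences}\label{sec:nonexistence}

\subsection{Rotation numbers}

The following invariant records how quickly a map to the circle winds along the fixed sets of the involutions $\sigma_n$.

\begin{defn}\label{def:rotation}
Let $B$ be a compact metrizable $G$-space, and let $B_n$ be the fixed set of $\sigma_n$. A real number $\kappa$ is a \emph{rotation number} of $B$ if there are a map $u\colon B\to S^1$ and lifts $\tilde u_n\colon B_n\to\R$ of $u|_{B_n}$, for $n\ge0$, such that
\begin{enumerate}
\item $\tilde u_n=\tilde u_{n+1}$ on $B_n\cap B_{n+1}$, and
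\item $|\tilde u_n(b)-n\kappa|$ is bounded independently of $n$ and $b\in B_n$.
\end{enumerate}
Let $\cR(B)$ denote the set of rotation numbers of $B$.
\end{defn}

\begin{prop}\label{prop:invariance}
If $B$ and $B'$ are $G$-equivariantly cell-like equivalent, then $\cR(B)=\cR(B')$.
\end{prop}

\begin{proof}
It suffices to consider a single equivariant cell-like map $f\colon B'\to B$. Since $f(B'_n)\subset B_n$, composing $u$ and the lifts $\tilde u_n$ with $f$ shows that $\cR(B)\subset\cR(B')$.

Conversely, suppose that $u'$ and $\tilde u'_n$ exhibit $\kappa$ as a rotation number of $B'$. Write $u'=u\circ f+g$ as in Lemma~\ref{lem:celllike}(1). The function $g$ is bounded, so the functions $\tilde u'_n-g$ still satisfy both conditions of Definition~\ref{def:rotation}. They are lifts of $u\circ f$.

By Lemma~\ref{lem:celllike}(2), the map $B'_n\to B_n$ is surjective with connected fibers. On each fiber, $\tilde u'_n-g$ is a lift of a constant map, so it is constant. A continuous surjection of compact Hausdorff spaces is a quotient map. Hence $\tilde u'_n-g=\tilde u_n\circ f$ for a lift $\tilde u_n$ of $u|_{B_n}$, and these lifts satisfy condition (2).

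By Lemma~\ref{lem:involutions}(1), the group $\langle\sigma_n,\sigma_{n+1}\rangle$ is a finite $2$-group. So $B'_n\cap B'_{n+1}\to B_n\cap B_{n+1}$ is surjective, again by Lemma~\ref{lem:celllike}(2). Condition (1) therefore passes from $B'$ to $B$, and $\kappa\in\cR(B)$.
\end{proof}

\subsection{The boundaries of $X_\theta$}

\begin{lemma}\label{lem:countable}
The set $\cR(\p X_\theta)$ is countable.
\end{lemma}

\begin{proof}
The group $\check H^1(\p X_\theta;\Z)$ is countable, so it suffices to show that the class of $u$ determines $\kappa$. Suppose that $(u,\tilde u_n)$ and $(u',\tilde u'_n)$ exhibit rotation numbers $\kappa$ and $\kappa'$, and that $u'-u$ has a lift $g$.

The function $\tilde u'_n-\tilde u_n-g$ takes values in $2\pi\Z$, so it is constant on the circle $\p P_n$. Consecutive circles intersect by Lemma~\ref{lem:involutions}(2), and condition (1) shows that the constant does not depend on $n$. Since $g$ is bounded, condition (2) implies that $n(\kappa'-\kappa)$ is bounded. Thus $\kappa=\kappa'$.
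\end{proof}

\begin{lemma}\label{lem:theta}
The number $\theta/2$ lies in $\cR(\p X_\theta)$.
\end{lemma}

\begin{proof}
Let $u=u_\theta$. By Lemmas~\ref{lem:semicircle} and~\ref{lem:involutions}(3), the map $u$ has a lift $\tilde u_n$ on $\overline{U_n}$ whose values differ by at most $\pi$. The set $U_n\cap U_{n+1}$ is convex and contains $L_n$. We may therefore choose the lifts inductively so that $\tilde u_0(F_\theta(1))=0$ and $\tilde u_n=\tilde u_{n+1}$ on $U_n\cap U_{n+1}$.

By \eqref{eq:fixed}, the fixed set of $\sigma_n$ in $\p X_\theta$ lies in $\overline{U_n}$. Again by \eqref{eq:fixed}, a boundary point fixed by both $\sigma_n$ and $\sigma_{n+1}$ is a limit of points of $X_\theta$ fixed by both. These points lie in $U_n\cap U_{n+1}$. By continuity, the lifts satisfy condition (1) of Definition~\ref{def:rotation}.

To check condition (2), note that $\mu^k\in\Delta_{2k}\cap\Delta_{2k+1}$ and $\mu^{k+1}\in\Delta_{2k+1}\cap\Delta_{2k+2}$. By \eqref{eq:arg}, the function $\tilde u_{2k+1}\circ F_\theta$ is a branch of the argument on $\Delta_{2k+1}$. So it changes by $\theta$ along the side from $\mu^k$ to $\mu^{k+1}$. By induction,
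\[
\tilde u_{2k}(F_\theta(\mu^k))=\tilde u_{2k+1}(F_\theta(\mu^k))=k\theta .
\]
Hence $|\tilde u_n-n\theta/2|\le\pi+|\theta|/2$ on all of $\overline{U_n}$.
\end{proof}

\begin{thm}\label{thm:main}
There is a group $G$ that acts geometrically on $3$-dimensional $\CAT(0)$ spaces $X_\theta$, indexed by an open interval, with the following property. For each $\theta$, there are only countably many $\theta'$ such that $\p X_{\theta'}$ is $G$-equivariantly cell-like equivalent to $\p X_\theta$. In particular, $G$ has continuum many boundaries, no two of which are $G$-equivariantly cell-like equivalent.
\end{thm}

\begin{proof}
Take $G$ and $X_\theta$, for $\theta\in I$, as in Section~\ref{sec:reflections}. If $\p X_{\theta'}$ is $G$-equivariantly cell-like equivalent to $\p X_\theta$, then Lemma~\ref{lem:theta} and Proposition~\ref{prop:invariance} give
\[
\theta'/2\in\cR(\p X_{\theta'})=\cR(\p X_\theta).
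\]
The last set is countable by Lemma~\ref{lem:countable}. So the interval $I$ is partitioned into countable equivalence classes, and there must be continuum many of them.
\end{proof}

\begin{remark}
The proof uses only that point preimages have the \v{C}ech cohomology of a point with coefficients in $\Z$ and in $\Z/2$. Theorem~\ref{thm:main} therefore also holds for the coarser equivalence relation generated by equivariant maps with acyclic point preimages.
\end{remark}

\end{document}
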